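\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\inv}{^{-1}}
\newcommand{\Up}{\Upsilon}
\newcommand{\hG}{\hat\Gamma}
\newcommand{\hg}{\hat\gamma}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

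\title[Joinings on regular covers]{On joining classification and the limits of factor rigidity for geometrically infinite hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U$ be a horospherical subgroup of $\SO(n,1)^\circ$. We show that every ergodic $U$-joining between two infinite volume regular covers of compact, or Zariski dense convex cocompact, hyperbolic manifolds is a finite cover self-joining. The deck groups are arbitrary, and so are the ergodic invariant Radon measures on the non-wandering sets. For infinite covers, this was known only for the Haar measure on $\Z$- and $\Z^2$-covers of compact surfaces.

We also show that Ratner's rigidity theorem fails if only one of the two manifolds is assumed to be such a cover. There are counterexamples for the Haar measure on every $\Z^d$-cover of a compact surface with $d\ge3$, and there are counterexamples among finitely generated Kleinian groups.
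\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Ratner82,Ratner83}, Ratner showed that measurable isomorphisms and ergodic joinings of horocycle flows on hyperbolic surfaces of finite area all have an algebraic origin. Her measure classification theorem \cite{Ratner91} extends this to unipotent flows with a finite invariant measure. There is no such general theorem for infinite Radon measures.

On a geometrically finite manifold, the relevant horospherical invariant measure is the Burger-Roblin measure \cite{Burger,Roblin03,Winter}. Flaminio and Spatzier began the study of rigidity in this setting in \cite{FS}. Joinings were classified in dimensions two and three by Mohammadi and Oh in \cite{MO}, and in all dimensions by Warren in \cite{Warren}, with restrictions when cusps are present.

The best understood geometrically infinite manifolds are the regular covers of compact ones. They may carry uncountably many ergodic horospherical invariant Radon measures, as Babillot and Ledrappier found in \cite{BL}. These measures have been classified in increasing generality in \cite{Sarig,LS,OhPan,LL}; see \cite{ChoiKim} for higher rank.

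Much less is known about their joinings. In \cite{Pan}, Pan classifies joinings of the Haar measure on a $\Z$- or $\Z^2$-cover of a compact surface with the Haar measure on an arbitrary second surface. As she points out, the proof depends in an essential way on the ergodicity of the geodesic flow, which fails on $\Z^d$-covers for $d\ge3$ \cite{Rees}. The proofs in \cite{FS,MO,Warren} also need typical geodesics to return to a compact set. To our knowledge, the problem has remained open for $\Z^d$-covers with $d\ge3$, for general deck groups, and for the Babillot-Ledrappier measures even when $d=1$.

Our aim is to solve this problem for all deck groups and all invariant measures, and to show that without recurrence of the geodesic flow the answer depends on the second manifold.

Let $G=\SO(n,1)^\circ$ with $n\ge2$, and let $U$ be a horospherical subgroup. Adapting a term from \cite{LS}, we call $\Gamma<G$ \emph{periodic} if
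\begin{center}
$\Gamma$ is a nontrivial normal subgroup of a torsion-free, Zariski dense,\\ convex cocompact subgroup $\hG<G$.
\end{center}
The group $\hG$ may be a cocompact lattice. We write $\cM(\Gamma)$ for the set of $U$-invariant ergodic Radon measures on $\Gamma\backslash G$ that are carried by the horospheres based in the limit set. The last condition is vacuous if $\hG$ is cocompact. For discrete subgroups $\Gamma_1,\Gamma_2$, put
\[X_i:=\Gamma_i\backslash G\quad\text{and}\quad Z:=X_1\times X_2.\]

We begin with the statement for maps.

\begin{theorem}\label{thm:maps}
Let $\Gamma_1,\Gamma_2$ be periodic, let $m_1\in\cM(\Gamma_1)$, and let $\psi:(X_1,m_1)\to X_2$ be measurable and $U$-equivariant. Then there are $g_0\in G$ and $u\in U$ such that
\begin{itemize}
\item $g_0\Gamma_1g_0\inv\subseteq\Gamma_2$, and
\item $\psi(\Gamma_1g)=\Gamma_2g_0gu$ almost everywhere.
\end{itemize}
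If $\psi$ is an isomorphism onto $(X_2,m_2)$ with $m_2\in\cM(\Gamma_2)$, then $g_0\Gamma_1g_0\inv=\Gamma_2$.
\end{theorem}

We use the terminology of \cite{MO,Pan,Warren} for joinings, writing $\Delta$ for the diagonal embedding of $G$ in $G\times G$.

\begin{definition}
A \emph{$U$-joining} of $m_1$ and $m_2$ is a $\Delta(U)$-invariant measure on $Z$ whose projection to $X_i$ is a positive multiple of $m_i$ for $i=1,2$.
\end{definition}

\begin{definition}
Suppose that $\Gamma_0=\Gamma_1\cap g_0\inv\Gamma_2g_0$ has finite index in both $\Gamma_1$ and $g_0\inv\Gamma_2g_0$, and let $u\in U$. Lift $m_1$ to the finite cover $\Gamma_0\backslash G$, and push it forward by $\Gamma_0g\mapsto(\Gamma_1g,\Gamma_2g_0gu)$. Any positive multiple of the resulting measure is called a \emph{finite cover self-joining}.
\end{definition}

\begin{theorem}\label{thm:joinings}
Let $\Gamma_1,\Gamma_2$ be periodic groups of infinite covolume, and let $m_i\in\cM(\Gamma_i)$. Then every ergodic $U$-joining of $m_1$ and $m_2$ is a finite cover self-joining.
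\end{theorem}

Both theorems follow from Theorem \ref{thm:main}, which makes no assumption on the second projection. When $\hG_1$ and $\Gamma_2$ are cocompact, Theorem \ref{thm:main} describes all $\Delta(U)$-invariant ergodic Radon measures on $Z$. In dimensions two and three, the conservative ones were classified in \cite{MO2} for geometrically finite $\Gamma_1$.

In Pan's theorem the group $\Gamma_2$ is arbitrary. For $d\ge3$ the statement in that form is false. Call a $U$-equivariant map $X_1\to X_2$ \emph{algebraic} if, up to a null set, its graph lies in a single set of the form $z\Delta(G)(1_G,u)$ with $z\in Z$ and $u\in U$. We do not require this set to be closed.

\begin{theorem}\label{thm:surface}
Let $\Gamma_1\backslash\HH^2$ be a $\Z^d$-cover of a compact oriented hyperbolic surface, with $d\ge3$. There is a hyperbolic surface $\Gamma_2\backslash\HH^2$ such that
\begin{itemize}
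\item the length spectra of the two surfaces are disjoint, and
\item their horocycle flows, with the Haar measures, are isomorphic by a non-algebraic map.
\end{itemize}
\end{theorem}

Rigidity also fails for finitely generated groups. The \emph{exponent} of $m\in\cM(\Gamma)$, defined in \S\ref{sec:measures}, is the dimension of the associated conformal density. On a $\Z$-cover, the Babillot-Ledrappier measures belong to $\cM(\Gamma)$ and their exponents are unbounded \cite{BL,OhPan}.

\begin{theorem}\label{thm:kleinian}
Let $\Gamma_1$ be the fiber group of a closed oriented hyperbolic $3$-manifold that fibers over the circle. For every $m_1\in\cM(\Gamma_1)$ of sufficiently large exponent, there are a singly degenerate surface group $\Gamma_2$, a $U$-invariant ergodic Radon measure $m_2$ on $X_2$, and a non-algebraic $U$-equivariant isomorphism $(X_1,m_1)\to(X_2,m_2)$.
\end{theorem}

Our starting point is the idea that drives \cite{Warren}, building on \cite{FS,MO}: Ratner's polynomial divergence can be used in infinite volume once one knows that return times along a $U$-orbit do not concentrate near varieties. There the return times are modeled by the Patterson-Sullivan measure, and in \cite{Pan} they are estimated by symbolic dynamics. We instead weight the Lebesgue measure on the orbit by an integrable function on $X_1$, and show that the result is doubling and non-concentrated at every scale (Proposition \ref{prop:nonconc}). The argument is in the spirit of Roblin's shadow principle for normal subgroups \cite{Roblin05}, and uses the reparametrization of horospheres from \cite{LL}.

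We do not follow the earlier proofs in seeking equivariance under the opposite horospherical subgroup, which is where they use recurrence. We prove instead that at time $s$ along a typical geodesic ray, the local holonomy of the first manifold appears in the second up to an error $O(e^{-s})$. A periodic $\Gamma_2$ has only finitely many local configurations, and this forces algebraicity. Conversely, manifolds that approach each other slightly faster than $e^{-s}$ have isomorphic flows, and this produces the counterexamples.

In \S\ref{sec:prelim} we fix notation and recall the results we need on invariant measures. Non-concentration is proved in \S\ref{sec:nonconc}, and the $O(e^{-s})$ estimate, for set-valued maps into an arbitrary quotient of $G$, in \S\ref{sec:rigidity}. Theorems \ref{thm:maps} and \ref{thm:joinings} are proved in \S\ref{sec:joinings}, and Theorems \ref{thm:surface} and \ref{thm:kleinian} in \S\ref{sec:exotic}.

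\section{Preliminaries and notation}\label{sec:prelim}

The following notation is used in all sections.
\begin{itemize}
\item $o\in\HH^n$ is a base point with stabilizer $K$, the group $A=\{a_s\}$ gives the frame flow, and $M$ is the centralizer of $A$ in $K$.
\item $U=\{u_t\}$ and the opposite subgroup $U^-=\{v_t\}$ are parametrized by $t\in\R^{n-1}$, with
\[a_{-s}u_ta_s=u_{e^st}\quad\text{and}\quad a_{-s}v_ta_s=v_{e^{-s}t}.\]
We put $P=MAU$ and $P^-=MAU^-$.
\item $g^\pm=\lim_{s\to\pm\infty}ga_so\in\partial\HH^n$. The point $g^-$ depends only on $gP$, and $g^+$ only on $gP^-$.
\item $B(t,T)$ is an open Euclidean ball in $\R^{n-1}$, and $B(T)=B(0,T)$.
\item $f\ll f'$ means $f\le Cf'$ for a constant $C$, and $f\asymp f'$ means $f\ll f'\ll f$.
\end{itemize}

The group $G$ acts by M\"obius maps on $G/P^-=\R^{n-1}\cup\{\infty\}$. We call $k\inv\cdot\infty$ the \emph{pole} of $k\in G$. If $t\in\R^{n-1}$ is not the pole, then $ku_t=u_{k\cdot t}\,p(k,t)$, where $p(k,t)\in P^-$ depends smoothly on $(k,t)$. Conjugating by $a_s$ gives
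\begin{equation}\label{eq:bruhat}
(a_{-s}ka_s)\,u_{e^st}=u_{e^s(k\cdot t)}\,\big(a_{-s}p(k,t)a_s\big).
\end{equation}
For $s\ge0$, the last factor is bounded, or close to $1_G$, whenever $p(k,t)$ is.

Give $\fg=\operatorname{Lie}(G)$ a Euclidean norm for which the eigenspaces of $\Ad(a_1)$ are orthogonal and the generator of $A$ has norm one. Let $d$ denote the resulting left-invariant metric on $G$, the induced metric on any $\Gamma\backslash G$, and the Hausdorff distance between finite sets. Right translation by $g$ is $\|\Ad(g\inv)\|$-Lipschitz, so right translation by $a_s$ is $e^{|s|}$-Lipschitz. Hyperbolic distance is denoted by $\dist$. Recall that the vectors of $\fg$ fixed by $\Ad(U)$ are exactly those of $\fu=\operatorname{Lie}(U)$.

\begin{lemma}\label{lem:lie}
\leavevmode
\begin{enumerate}
\item For $W\in\fg$ and $s\ge0$, we have $|\Ad(a_s)W|\ll e^{-s}\sup_{t\in B(e^s)}|\Ad(u_{-t})W|$.
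\item Let $\Gamma$ be discrete and $y,y_j\in\Gamma\backslash G$. If $s_j\to\infty$ and $d(y_ja_{-s_j},ya_{-s_j})\ll e^{-s_j}$, then a subsequence of $(y_j)$ converges to a point of $yU$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi_\fu$ be the orthogonal projection to $\fu$. The kernel of the seminorm $W\mapsto\sup_{t\in B(1)}|\pi_\fu\Ad(u_{-t})W|$ is $\Ad(U)$-invariant and contains no nonzero fixed vector. It is therefore zero, and the seminorm is a norm. Now (1) follows from the identity
\[\pi_\fu\Ad(u_{-e^st})W=e^s\pi_\fu\Ad(u_{-t})\Ad(a_s)W.\]
In (2) we have $y_j=y\exp(\Ad(a_{-s_j})W_j)$ with $|W_j|\ll e^{-s_j}$. The vectors $\Ad(a_{-s_j})W_j$ are bounded, and their limit points lie in $\fu$.
\end{proof}

\subsection{Periodic groups}\label{sec:periodic}

Let $\Gamma\lhd\hG$ be periodic and $X=\Gamma\backslash G$. The two groups have the same limit set $\Lambda$. All nontrivial elements of $\Gamma$ are loxodromic, so $U$ acts freely on $X$. Their pairs of fixed points are dense in $\Lambda\times\Lambda$.

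No nonempty relatively open subset of $\Lambda$ lies in a proper subvariety of $\partial\HH^n$. Indeed, finitely many translates of such a subset cover $\Lambda$, which is Zariski dense in the irreducible variety $\partial\HH^n$.

Put $\cE=\{\Gamma g:g^-\in\Lambda\}$. By convex cocompactness, there is a compact set $\Omega_0\subset G$ with
\[\{g\in G:g^\pm\in\Lambda\}=\hG\Omega_0.\]
If $x=\Gamma g\in\cE$, then $(gu)^+\in\Lambda$ for some $u\in U$. Hence for all large $s$,
\begin{equation}\label{eq:ray}
ga_{-s}=\hg_sh_s\quad\text{and}\quad\Stab(xa_{-s})=h_s\inv\Gamma h_s,
\end{equation}
where $\hg_s\in\hG$ and $h_s$ lies in a compact set that does not depend on $x$. The second equality holds because $\Gamma$ is normal.

\subsection{Invariant measures and generic points}\label{sec:measures}

The elements of $\cM(\Gamma)$ are the $U$-invariant ergodic Radon measures carried by $\cE$. Landesberg and Lindenstrauss proved that every $m\in\cM(\Gamma)$ is quasi-invariant under $MA$ \cite[Corollaries 1.1 and 1.4]{LL}. By ergodicity, $MA$ multiplies $m$ by a character. The \emph{exponent} $\delta$ of $m$ is defined by
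\begin{equation}\label{eq:exponent}
m(Ea_s)=e^{(n-1-\delta)s}m(E).
\end{equation}
In the Iwasawa coordinates $g=ka_su_t$, the lift of $m$ to $G$ then has the form
\begin{equation}\label{eq:lift}
d\tilde m=e^{-\delta s}\,d\nu(k)\,ds\,dt
\end{equation}
for a finite measure $\nu$ on $K$. Let $r(\Gamma g)=\dist(\Gamma o,go)$. If $\dist(o,ka_su_to)\le R$, then $|s|\le R$ and $|t|\ll e^R$. Therefore
\begin{equation}\label{eq:growth}
m\{r\le R\}\ll e^{(|\delta|+n)R}.
\end{equation}
Let $w$ be the multiple of $e^{-(|\delta|+n+1)r}$ for which $\bar m:=wm$ is a probability measure. Note that
\begin{equation}\label{eq:slow}
w(xg)\asymp w(x)\quad\text{uniformly for $x\in X$ and $g$ in a compact set.}
\end{equation}
For $x\in X$, define a measure on $\R^{n-1}$ by
\[d\lambda_x(t)=w(xu_t)\,dt.\]

Now let $\Gamma_1=\Gamma$, and let $\Gamma_2$ be any discrete subgroup. For $z=(x,y)\in Z$ we write $zu=(xu,yu)$, and $\mu(g,g')$ denotes the image of a measure $\mu$ on $Z$ under right translation by $(g,g')$. We say that $\mu$ \emph{lies over} $m$ if it is $\Delta(U)$-invariant and projects to $m$ on $X_1$. In that case $d\bar\mu(x,y):=w(x)\,d\mu(x,y)$ is a probability measure.

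If $\mu$ is also ergodic and $f$ is a bounded Borel function, then the ratio ergodic theorem for free $\R^{n-1}$-actions \cite{Hochman} gives
\begin{equation}\label{eq:ratio}
\lim_{T\to\infty}\frac1{\lambda_x(B(T))}\int_{B(T)}f(zu_t)\,d\lambda_x(t)=\int f\,d\bar\mu
\end{equation}
for $\mu$-a.e.\ $z=(x,y)$. The same holds on $(X_1,m)$. Call $z$ \emph{generic} for $\mu$ if \eqref{eq:ratio} holds for all $f\in C_c(Z)$. Almost every point is generic.

\begin{lemma}\label{lem:generic}
Let $\mu,\mu'$ be ergodic measures lying over $m$, and let $u\in U$. If $z$ is generic for $\mu$ and $z(1_G,u)$ is generic for $\mu'$, then $\mu'=\mu(1_G,u)$.
\end{lemma}

\begin{proof}
Translation by $(1_G,u)$ commutes with $\Delta(U)$ and does not change the first coordinate. So $z(1_G,u)$ is also generic for $\mu(1_G,u)$.
\end{proof}

Finally, suppose that a Borel map commutes almost everywhere with each element of a closed subgroup $H\le P$. Then it agrees almost everywhere with a map that is strictly $H$-equivariant on an $H$-invariant conull Borel set \cite[Proposition B.5]{Zimmer}. We always use such a version.

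\section{Non-concentration of return times near varieties}\label{sec:nonconc}

In this section, $\Gamma=\Gamma_1$ is periodic and $m\in\cM(\Gamma)$. For $x=\Gamma g\in\cE$, let
\[\Lambda_x=\Lambda_g=\{t\in\R^{n-1}:(gu_t)^+\in\Lambda\}.\]
Then $\Lambda_{xu_ta_{-s}}=e^{-s}(\Lambda_x-t)$. A ball $B(t,T)$ is \emph{admissible} for $x$ if $B(t,T/2)$ meets $\Lambda_x$. For each compact $L\subseteq\cE$, there is $T_L$ such that $B(T)$ is admissible for all $x\in L$ and $T\ge T_L$.

The main result of the section takes the place of the estimates for the Patterson-Sullivan measure in \cite[\S\S3--4]{Warren}, and of the window property in \cite{Pan}. Its constants are uniform on the whole of $\cE$.

\begin{proposition}\label{prop:nonconc}
There is $D>0$, and for each $q\ge1$ there is $c>0$, such that the following hold whenever $x\in\cE$ and $B=B(t,T)$ is admissible for $x$.
\begin{enumerate}
\item $\lambda_x(B(t,5T))\le D\lambda_x(B)$.
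\item For each polynomial $Q$ of degree at most $q$ with values in $\R$ or $\fg$,
\[\lambda_x\Big\{t'\in B:|Q(t')|\ge c\sup_B|Q|\Big\}\ge c\,\lambda_x(B).\]
\end{enumerate}
\end{proposition}

We first record how the measures $\lambda_x$ transform under M\"obius maps.

\begin{lemma}\label{lem:transport}
Let $\cK\subset G\times\R^{n-1}$ be a compact set of pairs $(k,t)$ with $k\cdot t\ne\infty$. If $x\in X$, $s\ge0$, and $E$ is a Borel set with $\{k\}\times E\subseteq\cK$, then
\[\lambda_{xka_s}(e^sE)\asymp\lambda_{xa_s}\big(e^s(k\cdot E)\big).\]
The constants depend only on $\cK$ and $w$.
\end{lemma}

\begin{proof}
After division by $e^{(n-1)s}$, the two sides are $\int_Ew(xku_ta_s)\,dt$ and $\int_{k\cdot E}w(xu_ta_s)\,dt$. We have $xku_ta_s=xu_{k\cdot t}a_s(a_{-s}p(k,t)a_s)$, and the last factor is bounded. The Jacobian of $t\mapsto k\cdot t$ is bounded above and below on $\cK$. The claim follows from \eqref{eq:slow}.
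\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nonconc}]
Choose $t_0\in\Lambda_x\cap B(t,T/2)$. Then $B(t_0,T/2)\subseteq B$ and $B(t,5T)\subseteq B(t_0,6T)$.

(1) Replacing $x$ by $xu_{t_0}$, it is enough to show that $\lambda_x(B(2T))\ll\lambda_x(B(T))$ when $0\in\Lambda_x$. For $T\le1$ this follows from \eqref{eq:slow}. Let $T=e^s>1$. Then $xa_{-s}=\Gamma\hg h$ with $\hg\in\hG$ and $h\in\Omega_0$, and the stabilizer of this point is $h\inv\Gamma h$.

Since $h^\pm\in\Lambda$, some $\gamma\in\Gamma$ has its attracting fixed point close to $h^+$ and its repelling fixed point close to $h^-$. After replacing $\gamma$ by a power, the element $k=h\inv\gamma h$ maps the closure of $B(2)$ into $B(1)$. The same $\gamma$ works for all nearby $h$. Covering $\Omega_0$ by finitely many compact neighborhoods, we may assume that $\{k\}\times B(2)$ lies in a fixed set $\cK$ as in Lemma \ref{lem:transport}. Since $xa_{-s}ka_s=x$, that lemma gives
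\[\lambda_x(B(2T))\asymp\lambda_x\big(e^s(k\cdot B(2))\big)\le\lambda_x(B(T)).\]

(2) Let $B_0=B(t_0,T/4)$. We claim that
\[\sup_{B_0\cap\Lambda_x}|Q|\gg\sup_{B_0}|Q|.\]
After translating and rescaling, we may replace $B_0$ by $B(1)$ and $\Lambda_x$ by $\Lambda_h$ with $h\in\Omega_0$. If the claim fails, there are $h_j\to h$ in $\Omega_0$ and polynomials $Q_j\to Q\ne0$ of degree at most $q$ with $\sup_{B(1)\cap\Lambda_{h_j}}|Q_j|\to0$. Every point of $B(1)\cap\Lambda_h$ is a limit of points of $B(1)\cap\Lambda_{h_j}$. So $Q$ vanishes on the nonempty set $B(1)\cap\Lambda_h$, which contradicts \S\ref{sec:periodic}.

By equivalence of norms, $\sup_{B_0}|Q|\gg\sup_B|Q|$, and $|\nabla Q|\ll T\inv\sup_B|Q|$ on $B$. Thus $|Q|\gg\sup_B|Q|$ on a ball contained in $B$, which has radius $\gg T$ and is centered at a point of $\Lambda_x$. By (1), this ball has measure $\gg\lambda_x(B)$.
\end{proof}

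Let $\mu$ lie over $m$. For a Borel set $L\subseteq\cE\times X_2$ and $\alpha>0$, let $L[\alpha]$ be the set of $z=(x,y)\in L$ such that
\[\lambda_x\{t\in B(T):zu_t\notin L\}\le\alpha\,\lambda_x(B(T))\quad\text{whenever $B(T)$ is admissible for $x$}.\]
We use the same notation for subsets of $\cE$, which is the case where $X_2$ is replaced by a point.

\begin{corollary}\label{cor:maximal}
We have $1-\bar\mu(L[\alpha])\le(1+D/\alpha)(1-\bar\mu(L))$, and similarly for $\bar m$.
\end{corollary}

\begin{proof}
Let $F$ be the set of points at which the defining inequality fails for some $T\le T_0$. By the Vitali covering lemma and Proposition \ref{prop:nonconc}(1), for every $z=(x,y)$ with $x\in\cE$ and every $R>0$,
\[\lambda_x\{t\in B(R):zu_t\in F\}\le\frac D\alpha\,\lambda_x\{t\in B(R+T_0):zu_t\notin L\}.\]
Integrating against the invariant measure $\mu$ gives
\[R^{n-1}\bar\mu(F)\le\frac D\alpha(R+T_0)^{n-1}(1-\bar\mu(L)).\]
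Let $R\to\infty$, and then $T_0\to\infty$.
\end{proof}

\section{Asymptotic rigidity of $U$-equivariant set-valued maps}\label{sec:rigidity}

In this section, $\Gamma_1$ is periodic, $m\in\cM(\Gamma_1)$, and $\Gamma_2$ is an \emph{arbitrary} discrete subgroup of $G$. Let
\[\Up:\cE_0\to\{\text{subsets of $X_2$ with $\ell$ elements}\}\]
be a $U$-equivariant Borel map on a $U$-invariant conull set $\cE_0\subseteq\cE$. Let $\mu_\Up$ be the measure lying over $m$ whose fiber measure at $x$ is uniform on $\Up(x)$. We assume that $\mu_\Up$ is ergodic, which is automatic if $\ell=1$. Our goal is the following theorem.

\begin{theorem}\label{thm:asymptotic}
For $m$-a.e.\ $x$ and every $R>0$, there is $C>0$ such that for all large $s$,
\[d\big(\Up(x)a_{-s}k,\ \Up(x)a_{-s}\big)\le Ce^{-s}\]
for every $k\in\Stab(xa_{-s})$ with $d(k,1_G)\le R$.
\end{theorem}

Polynomial divergence enters through the next proposition.

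\begin{proposition}\label{prop:key}
There is $\alpha>0$, depending only on $m$, with the following property. For each compact $L\subseteq\cE_0$ on which $\Up$ is continuous, there is $\eta>0$ such that if
\[p\in P^-,\qquad x,xp\in L[\alpha],\qquad s\ge0,\qquad d(a_spa_{-s},1_G)\le\eta,\]
then $d\big(\Up(x)pa_{-s},\ \Up(xp)a_{-s}\big)\le e^{-s}$.
\end{proposition}

We will apply it first with $p\in MA$ to obtain the following statement, and then with $p\in U^-$ to obtain Theorem \ref{thm:asymptotic}.

\begin{proposition}\label{prop:MA}
There is $u\in U$ such that $x\mapsto\Up(x)u$ agrees almost everywhere with a $P$-equivariant map.
\end{proposition}

\subsection{Comparison of nearby orbits}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Put $x'=xp$ and $k=a_spa_{-s}$. For $t\in B(e^s)$, equation \eqref{eq:bruhat} reads
\[pu_t=u_{\theta(t)}p_t,\qquad\text{where }\theta(t)=e^s\big(k\cdot(e^{-s}t)\big)\text{ and }d(p_t,1_G)\ll\eta.\]
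The M\"obius map $k$ fixes $0$ and is $C^1$-close to the identity on $B(1)$. So if $\eta$ is less than an absolute constant, then $B(T/2)\subseteq\theta(B(T))\subseteq B(2T)$ for all $T\le e^s$. Moreover, Lemma \ref{lem:transport}, applied at $xa_{-s}$, gives $\lambda_{x'}(E)\asymp\lambda_x(\theta(E))$ for $E\subseteq B(e^s)$.

Call $t\in B(e^s)$ \emph{good} if $x'u_t\in L$ and $xu_{\theta(t)}\in L$. Note that $0$ is good. For $2T_L\le T\le e^s$, Proposition \ref{prop:nonconc}(1) gives
\[\lambda_x(B(2T))\le D\lambda_x(B(T/2))\ll\lambda_{x'}(B(T)).\]
Since $x,x'\in L[\alpha]$, it follows that
\begin{equation}\label{eq:bad}
\lambda_{x'}\{t\in B(T):t\text{ is not good}\}\le C_1\alpha\,\lambda_{x'}(B(T)),
\end{equation}
where $C_1$ depends only on $m$. Let $c\le1$ be the constant of Proposition \ref{prop:nonconc}(2) for $q=2$, and fix $\alpha<c/C_1$.

By compactness, there is a small $\rho>0$ such that for every $x''\in L$,
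\begin{equation}\label{eq:inj}
(y,W)\mapsto y\exp W\quad\text{is injective on }\Up(x'')\times\{|W|\le\rho\}.
\end{equation}
Choose $0<\eps<c\rho$ so that $|W|<\eps$ implies $\sup_{t\in B(2T_L)}|\Ad(u_{-t})W|<\rho$. We have
\[\Up(x)pu_t=\Up(xu_{\theta(t)})p_t\quad\text{and}\quad\Up(x')u_t=\Up(xu_{\theta(t)}p_t).\]
Since $\Up$ is uniformly continuous on $L$, we can choose $\eta$ so that for good $t$, every point of either of these two sets has the form $y\exp W$, with $y$ in the other set and $|W|<\eps$.

Let $y'\in\Up(x')$ and $y=y'\exp W\in\Up(x)p$ with $|W|<\eps$. As $0$ is good, every point of $\Up(x')$ and of $\Up(x)p$ belongs to such a pair. Put $Q(t)=\Ad(u_{-t})W$. This is a polynomial of degree at most $2$, and $yu_t=y'u_t\exp Q(t)$.

We claim that $|Q|\le\rho$ on $B(e^s)$. If not, then $\sup_{B(T)}|Q|=\rho$ for some $T$ with $2T_L\le T\le e^s$. By Proposition \ref{prop:nonconc}(2) and \eqref{eq:bad}, there is a good $t$ with $c\rho\le|Q(t)|\le\rho$. Because $t$ is good, we also have $yu_t=y''\exp W'$ with $y''\in\Up(x'u_t)$ and $|W'|<\eps$. Then \eqref{eq:inj} forces $Q(t)=W'$, which contradicts $\eps<c\rho$.

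By the claim and Lemma \ref{lem:lie}(1), $|\Ad(a_s)W|\ll\rho e^{-s}$. Since $ya_{-s}=y'a_{-s}\exp(\Ad(a_s)W)$, the proposition follows if $\rho$ was chosen small enough.
\end{proof}

\subsection{Equivariance under $MA$}

\begin{proof}[Proof of Proposition \ref{prop:MA}]
Let $\mu=\mu_\Up$, and consider the group
\[H=\{(b,bu):b\in MA,\ u\in U,\ \mu(b,bu)\text{ is a multiple of }\mu\}.\]
We first show that $H$ projects onto $MA$. By Lusin's theorem and Corollary \ref{cor:maximal}, there is a set $L$ as in Proposition \ref{prop:key} with $m(L[\alpha])>0$. If $b\in MA$ is close to $1_G$, then the set of $x$ with $x,xb\in L[\alpha]$ has positive measure.

Let $\mu'$ be the multiple of $\mu(b,b)$ that lies over $m$. It is ergodic, and its fiber at $xb$ is $\Up(x)b$. We can choose $x$ as above so that all points of $\{xb\}\times\Up(x)b$ are generic for $\mu'$, and all points of $\{xb\}\times\Up(xb)$ are generic for $\mu$. Since $b$ commutes with $A$, Proposition \ref{prop:key} applies to $p=b$ for every $s\ge0$. By Lemma \ref{lem:lie}(2), the $U$-orbit of a point of $\Up(x)b$ meets $\Up(xb)$. By Lemma \ref{lem:generic}, $\mu=\mu'(1_G,u)$ for some $u\in U$. Thus the image of $H$ contains a neighborhood of the identity in the connected group $MA$, and so it is all of $MA$.

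The kernel of $H\to MA$ is identified with the closed group
\[U_\mu=\{u\in U:\mu(1_G,u)=\mu\}.\]
This group permutes the finite set $\Up(x)$ for a.e.\ $x$. Points of $X_2$ have discrete stabilizers, so $U_\mu$ is discrete. It is also normalized by $A$, because $H$ projects onto $MA$. Hence it is trivial, and $H\cong MA$.

Replacing $\mu$ by $\mu(1_G,u)$ conjugates $H$ by $(1_G,u)$. Since $a_1$ acts on $U$ by a nontrivial dilation, we can choose $u$ so that the new group $H$ contains $(a_1,a_1)$. This element is central in $H\cong MA$, which forces $H=\Delta(MA)$. This means that for each $b\in MA$ we have $\Up(xb)u=\Up(x)ub$ almost everywhere.
\end{proof}

\subsection{Almost invariance under stabilizers}

\begin{proof}[Proof of Theorem \ref{thm:asymptotic}]
Replacing $\Up(x)$ by $\Up(x)u$ moves $\Up(x)a_{-s}$ by $O(e^{-s})$. By Proposition \ref{prop:MA}, we may therefore assume that $\cE_0$ is $P$-invariant and $\Up$ is $P$-equivariant. It suffices to treat one value of $R$.

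For $h\in\Omega_0$, the set $\Lambda_h$ contains $0$, and it is unbounded because $h^-$ is not isolated in $\Lambda$. By compactness of $\Omega_0$, there is $R_1$ such that for each $x\in\cE$ and all large $s$, the set $\Lambda_{xa_{-s}}\cap B(R_1)$ contains two points at distance at least $4$. Given $k\in\Stab(xa_{-s})$ with $d(k,1_G)\le R$, one of these points is at distance at least $2$ from the pole of $k$. Let $B'$ be the unit ball centered at that point.

The set $\{k\}\times B'$ lies in a compact set $\cK$ as in Lemma \ref{lem:transport} that does not depend on $x$, $s$ or $k$. Thus there are $R_2>0$ and a compact set $\cB\subset MA$ containing $1_G$, also independent of $x,s,k$, such that
\begin{itemize}
\item $B'$ and $k\cdot B'$ are contained in $B(R_2)$, and
\item for $\tau\in B'$ we have $p(k,\tau)=bv$, with $b\in\cB$ and $v$ in a fixed compact subset of $U^-$.
\end{itemize}
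For $\tau\in B'$, write $t=e^s\tau$, $\theta(t)=e^s(k\cdot\tau)$ and $v'=a_{-s}va_s$. By \eqref{eq:bruhat},
\begin{equation}\label{eq:move}
a_{-s}ku_\tau a_s=u_{\theta(t)}bv',\quad\text{and hence}\quad xu_t=xu_{\theta(t)}bv'.
\end{equation}

Let $L_0\subseteq\cE_0$ be a compact set on which $\Up$ is continuous. By $P$-equivariance, $\Up$ is also continuous on $L=L_0\cB$. Conjugation by $b\in\cB$ is a linear similarity of $\R^{n-1}$. For any $x'\in\cE$ it identifies $\Lambda_{x'b}$ with $\Lambda_{x'}$, and by \eqref{eq:slow} it identifies $\lambda_{x'b}$ with $\lambda_{x'}$ up to a bounded factor. So there is $\alpha'>0$, independent of $L_0$, with
\[L_0[\alpha']\cB\subseteq L[\alpha].\]
Given $\eps>0$, Lusin's theorem and Corollary \ref{cor:maximal} allow us to choose $L_0$ so that $L_1=L_0[\alpha']$ satisfies $\bar m(L_1)>1-\eps$.

By \eqref{eq:ratio} and Proposition \ref{prop:nonconc}(1), for a.e.\ $x$ and all large $s$,
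\[\lambda_x\{t\in B(R_2e^s):xu_t\notin L_1\}\le\eps\lambda_x(B(R_2e^s))\ll\eps\lambda_x(e^sB').\]
By Lemma \ref{lem:transport}, $\lambda_x(E)\asymp\lambda_x(\theta(E))$ for $E\subseteq e^sB'$. None of the implied constants depends on $\eps$. So if $\eps$ is small enough, there is $t=e^s\tau\in e^sB'$ with $xu_t\in L_1$ and $xu_{\theta(t)}\in L_1$.

For this $t$, both $x_1=xu_{\theta(t)}b$ and $x_1v'=xu_t$ lie in $L[\alpha]$. Let $\eta$ be given by Proposition \ref{prop:key}, and fix $s_0$ so large that $d(a_{-s_0}va_{s_0},1_G)\le\eta$ for all the elements $v$ above. By \eqref{eq:move} and $P$-equivariance,
\[\Up(x_1)v'=\Up(x)a_{-s}ku_\tau a_s\quad\text{and}\quad\Up(x_1v')=\Up(x)a_{-s}u_\tau a_s.\]
Proposition \ref{prop:key}, applied to $x_1$ and $p=v'$ at time $s-s_0$, now gives
\[d\big(\Up(x)a_{-s}k\,u_\tau a_{s_0},\ \Up(x)a_{-s}\,u_\tau a_{s_0}\big)\le e^{s_0-s}.\]
Since $u_\tau a_{s_0}$ is bounded, the theorem follows.
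\end{proof}

\section{Joinings}\label{sec:joinings}

In this section, both $\Gamma_1$ and $\Gamma_2$ are periodic, $m\in\cM(\Gamma_1)$, and $\mu$ is an ergodic measure lying over $m$. We write $\mu_x$ for its fiber measures, which are probability measures on $X_2$ satisfying $\mu_{xu}=\mu_xu$. We prove the following more precise form of Theorems \ref{thm:maps} and \ref{thm:joinings}.

\begin{theorem}\label{thm:main}
One of the following holds.
\begin{enumerate}
\item $\Gamma_2$ is a lattice, and $\mu$ is the product of $m$ and the Haar probability measure.
\item There are $g_0\in G$ and $u\in U$ such that $\Gamma_1\cap g_0\inv\Gamma_2g_0$ has finite index in $\Gamma_1$, and for a.e.\ $x=\Gamma_1g$, the measure $\mu_x$ is uniform on the finite set $\{\Gamma_2g_0\gamma gu:\gamma\in\Gamma_1\}$.
\end{enumerate}
\end{theorem}

The reduction to set-valued maps is given by the next theorem, whose proof we defer to \S\ref{sec:fibers}.

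\begin{theorem}\label{thm:fibers}
Either case (1) of Theorem \ref{thm:main} holds, or $\mu=\mu_\Up$ for a map $\Up$ as in \S\ref{sec:rigidity}.
\end{theorem}

\subsection{Proof of Theorems \ref{thm:maps} and \ref{thm:joinings}}

The group $\hG_1$ acts on $X_2$ by right translation. For $\ell\ge1$, let
\[\cF=\{y\in X_2:|y\Gamma_1|\le\ell\}.\]
This set is $\hG_1$-invariant, because $\Gamma_1$ is normal. The following closing lemma is where the periodicity of $\Gamma_2$ is essential.

\begin{lemma}\label{lem:closing}
The set $\cF$ is uniformly discrete. There is a finite set $S\subset\Gamma_1$ such that:
\begin{enumerate}
\item $yS=y\Gamma_1$ for all $y\in\cF$;
\item if $\eps$ is small and $Y\subset X_2$ is a set of $\ell$ points with $d(Y\gamma,Y)\le\eps$ for all $\gamma\in S$, then every point of $Y$ is within $O(\eps)$ of $\cF$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose finitely many nontrivial $\gamma_i\in\Gamma_1$ whose fixed points do not lie on a proper subsphere, and put $\sigma_i=\gamma_i^{\ell!}$. The common centralizer of the $\sigma_i$ is trivial. Let $\hat F$ be the set of points of $\hG_2\backslash G$ fixed by all $\sigma_i$.

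\textbf{Claim:} $\hat F$ is finite. For small $\eps$, a point of $\hG_2\backslash G$ that is moved by at most $\eps$ by each $\sigma_i$ is within $O(\eps)$ of $\hat F$.

Suppose that $\hG_2g_j$ is moved by at most $\eps_j$ by each $\sigma_i$, where $\eps_j\to0$. Then there are $\sigma_{ij}\in\hG_2$ with $d(g_j\inv\sigma_{ij}g_j,\sigma_i)\le\eps_j$. Since $\sigma_1$ is loxodromic, $g_jo$ is at bounded distance from the axis of $\sigma_{1j}$ for large $j$. By convex cocompactness, we may choose the representatives $g_j$ in a compact set. Along a subsequence, $g_j\to g$ and each $\sigma_{ij}$ is independent of $j$. Then $\sigma_{ij}=g\sigma_ig\inv$, so $\hG_2g\in\hat F$.

Write $g_j=gf_j$. Then $f_j\to1_G$ and $d(f_j\inv\sigma_if_j,\sigma_i)\le\eps_j$. The map $f\mapsto(f\inv\sigma_if)_i$ is an immersion, so $d(f_j,1_G)\ll\eps_j$. This proves the second assertion of the claim. Taking $\eps_j=0$, we see that every sequence in $\hat F$ has a constant subsequence, which proves the first.

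Let $F\subset X_2$ be the preimage of $\hat F$. It is uniformly discrete and contains $\cF$. It consists of finitely many orbits of the deck group $\hG_2/\Gamma_2$, which acts by isometries commuting with $G$. We can therefore choose a finite set $S\subset\Gamma_1$ containing the $\gamma_i$ such that (1) holds, and $|yS|>\ell$ for all $y\in F-\cF$. For the same reason, the distance between distinct points of $yS$ is bounded below uniformly in $y\in F$.

Let $Y$ be as in (2) and $y\in Y$. The points $y,y\gamma_i,\dots,y\gamma_i^\ell$ are all within $O(\eps)$ of $Y$, so two of them are within $O(\eps)$ of each other. Thus $d(y\gamma_i^j,y)\ll\eps$ for some $1\le j\le\ell$, and so $d(y\sigma_i,y)\ll\eps$. By the claim, $y$ is within $O(\eps)$ of some $y'\in F$. Every point of $y'S$ is then within $O(\eps)$ of $Y$. For small $\eps$ this implies $|y'S|\le\ell$, so $y'\in\cF$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:fibers}]
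We may assume that $\mu=\mu_\Up$. Let $x=\Gamma_1g$ satisfy Theorem \ref{thm:asymptotic}, write $ga_{-s}=\hg_sh_s$ as in \eqref{eq:ray}, and put
\[Y_s=\Up(x)a_{-s}h_s\inv=\Up(x)g\inv\hg_s.\]
Applying Theorem \ref{thm:asymptotic} to $k=h_s\inv\gamma h_s$, we obtain
\begin{equation}\label{eq:Ys}
d(Y_s\gamma,Y_s)\ll e^{-s}\quad\text{for all $\gamma\in S$ and all large $s$}.
\end{equation}

Let $y\in\Up(x)$. By Lemma \ref{lem:closing}, there are $y_s\in\cF$ with $d(ya_{-s},y_sh_s)\ll e^{-s}$. We have $y_sh_s=(y_s\hg_s\inv g)a_{-s}$, and the point $y_s\hg_s\inv g$ lies in the closed set $\cF g$. Lemma \ref{lem:lie}(2) shows that $y\in\cF gU$.

The set $\cF$ is countable and $\mu$ is ergodic. Hence there is $y_0=\Gamma_2g_0\in\cF$ such that $y\in y_0\Gamma_1gU$ for $\mu$-a.e.\ $(\Gamma_1g,y)$. The set $\{u\in U:y\in y_0\Gamma_1gu\}$ is finite, because $U$ acts freely on $X_2$. It is a $\Delta(U)$-invariant function of $(\Gamma_1g,y)$, because $U$ is abelian. By ergodicity again, there is $u\in U$ such that
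\[\Up(\Gamma_1g)\subseteq y_0\Gamma_1gu\quad\text{almost everywhere}.\]

It remains to prove equality. The set $Y_s'=\Up(x)u\inv g\inv\hg_s$ is contained in the single $\Gamma_1$-orbit $y_0\hg_s\Gamma_1\subseteq\cF$. It is within $O(e^{-s})$ of $Y_s$, so it also satisfies \eqref{eq:Ys}. Since $\cF$ is uniformly discrete, $Y_s'$ is $S$-invariant for large $s$. By Lemma \ref{lem:closing}(1), it is the whole orbit. Thus case (2) holds.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:maps} and \ref{thm:joinings}]
The first assertion of Theorem \ref{thm:maps} is Theorem \ref{thm:main} for the measure on the graph of $\psi$.

Now let $\mu$ be a joining as in Theorem \ref{thm:joinings}, or the graph of an isomorphism as in Theorem \ref{thm:maps}. Then case (2) of Theorem \ref{thm:main} holds for both projections. For the first projection it provides $g_0$ and $u$, and after translating $\mu$ we may assume that $u=1_G$. For the second it then provides $g_1\in G$ and $u'\in U$ such that $\Gamma_2\cap g_1\inv\Gamma_1g_1$ has finite index in $\Gamma_2$, and $\mu$ is carried by $\{(\Gamma_1g_1g'u',\Gamma_2g'):g'\in G\}$.

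Comparing the two descriptions, we see that $g(u')\inv g\inv$ lies in the countable set $\Gamma_1g_1\Gamma_2g_0$ for $\tilde m_1$-a.e.\ $g$. If $u'\ne1_G$, then its centralizer is contained in $MU$, so these $g$ lie in countably many cosets of $MU$. This contradicts \eqref{eq:lift}. Hence $u'=1_G$ and $g_1\in\Gamma_1g_0\inv\Gamma_2$. It follows that
\[[\Gamma_2:\Gamma_2\cap g_0\Gamma_1g_0\inv]=[\Gamma_2:\Gamma_2\cap g_1\inv\Gamma_1g_1].\]
This index is finite, and it equals one in the case of an isomorphism.
\end{proof}

\subsection{Finiteness of the fibers}\label{sec:fibers}

The function $(x,y)\mapsto\mu_x(\{y\})$ is $\Delta(U)$-invariant, so it is constant $\mu$-a.e. If the constant is positive, then it equals $1/\ell$ for some $\ell$, and $\mu=\mu_\Up$ where $\Up(x)$ is the set of atoms of $\mu_x$. Otherwise, almost every $\mu_x$ is non-atomic. Theorem \ref{thm:fibers} therefore follows from the next two lemmas, which follow the outline of \cite{Ratner83,MO,Warren} and of \cite{MO2}, respectively. As before, $U_\mu$ is the closed group $\{u\in U:\mu(1_G,u)=\mu\}$.

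\begin{lemma}
If almost every $\mu_x$ is non-atomic, then $U_\mu$ contains a nontrivial one-parameter subgroup.
\end{lemma}

\begin{proof}
It is enough to show that $U_\mu$ is not discrete. Let $c$ be as in Proposition \ref{prop:nonconc}(2) for $q=2$. By Corollary \ref{cor:maximal}, there is a compact set $L\subseteq\cE\times X_2$ of generic points with $\mu(L[c/3])>0$. Some fiber of $L[c/3]$ is uncountable. So $L[c/3]$ contains points $z=(x,y)$ and $z_j=(x,y\exp W_j)$ with $0\ne W_j\to0$. If infinitely many $W_j$ lie in $\fu$, we are done by Lemma \ref{lem:generic}.

Otherwise, $Q_j(t)=\Ad(u_{-t})W_j$ is nonconstant for large $j$. Given $\rho>0$, define $T_j$ by $\sup_{B(T_j)}|Q_j|=\rho$. Then $T_j\to\infty$, so $B(T_j)$ is eventually admissible for $x$. By Proposition \ref{prop:nonconc}(2), there is $t_j\in B(T_j)$ with
\[zu_{t_j}\in L,\qquad z_ju_{t_j}\in L,\qquad c\rho\le|Q_j(t_j)|\le\rho.\]
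Along a subsequence, $zu_{t_j}\to z_\infty$ and $Q_j(t_j)\to W$. Both $z_\infty$ and $z_\infty(1_G,\exp W)$ lie in $L$. For fixed $t$,
\[|\Ad(u_{-t})Q_j(t_j)-Q_j(t_j)|=|Q_j(t_j+t)-Q_j(t_j)|\ll\rho|t|/T_j\to0,\]
so $W\in\fu$. By Lemma \ref{lem:generic}, $\exp W\in U_\mu$. As $0<|W|\le\rho$ and $\rho$ is arbitrary, $U_\mu$ is not discrete.
\end{proof}

\begin{lemma}
If $U_\mu$ contains a nontrivial one-parameter subgroup $V$, then case (1) of Theorem \ref{thm:main} holds.
\end{lemma}

\begin{proof}
Almost every $\mu_x$ is a $V$-invariant probability measure. By Ratner's theorem \cite{Ratner91}, each $V$-ergodic probability measure on $X_2$ is the $H$-invariant measure on a closed orbit $\Gamma_2gH$, for some closed connected subgroup $H\supseteq V$. The noncompact group $H'=gHg\inv$ meets $\Gamma_2$ in a lattice. So it is unimodular and contains a loxodromic element.

If $H'$ fixed a point of $\partial\HH^n$, that point would be $g^-$, and $H$ would lie in $P$. A loxodromic element of $H$ would then act on $\operatorname{Lie}(H)$ with determinant of modulus different from one, since $\operatorname{Lie}(H)\cap\fu\ne0$. This contradicts unimodularity. A connected subgroup of $G$ with no fixed point in $\HH^n\cup\partial\HH^n$ preserves a totally geodesic subspace $\Pi$ and induces the identity component of its isometry group \cite{CG}. For $H'$ we have $g^-\in\partial\Pi$, because $gVg\inv$ preserves $\Pi$. The lattice $\Gamma_2\cap H'$ has no parabolic elements, so it acts cocompactly on $\Pi$. If $\Pi=\HH^n$, then $H=G$. Otherwise the orbit $\Gamma_2gH$ lies in the $U$-invariant set
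\[Y_\Pi=\{\Gamma_2g':(g')^-\in\Gamma_2\partial\Pi\}.\]
Only countably many subspaces $\Pi$ of positive dimension have a cocompact stabilizer in $\Gamma_2$. So it suffices to show that $\mu(X_1\times Y_\Pi)=0$ for each proper one.

Suppose not. Then $X_1\times Y_\Pi$ is conull. By cocompactness, there is $q$ such that every unit ball meets at most $q$ of the translates $\gamma\Pi$, $\gamma\in\Gamma_2$. Hence at most $q$ translates have a given point in their boundary. On $Y_\Pi$, define
\[f(\Gamma_2g)=\min\{\dist(go,\gamma\Pi):\gamma\in\Gamma_2,\ g^-\in\gamma\partial\Pi\}.\]
Fix $y=\Gamma_2g\in Y_\Pi$, and use the upper half-space model with $g^-=\infty$. The translates in this minimum are vertical, and $gu_to$ runs over a horizontal horosphere. So there are at most $q$ nonconstant affine functions $l_i$ such that, for each $R$, the function $\min_i|l_i|$ is bounded on $\{t:f(yu_t)\le R\}$.

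Let $Q=\prod l_i$. On the part of $B(T)$ where $f(yu_t)\le R$, we have $|Q|\ll T^{\deg Q-1}$, whereas $\sup_{B(T)}|Q|\gg T^{\deg Q}$. By Proposition \ref{prop:nonconc}(2) and \eqref{eq:ratio}, it follows that $\bar\mu\{(x,y):f(y)>R\}\ge c$, with $c>0$ independent of $R$. This is impossible, since $f$ is finite.
\end{proof}

\section{Non-algebraic isomorphisms}\label{sec:exotic}

In this section we prove Theorems \ref{thm:surface} and \ref{thm:kleinian}. Here $\Gamma_1$ is periodic, $m_1\in\cM(\Gamma_1)$, and $\Gamma_2$ is only assumed to be discrete. We need a test for algebraicity and a way to construct equivariant maps.

\begin{lemma}\label{lem:test}
If there is an algebraic map $(X_1,m_1)\to X_2$, then every finitely generated subgroup of $\Gamma_1$ is conjugate in $G$ to a subgroup of $\Gamma_2$.
\end{lemma}

\begin{proof}
The graph lies in $\{(\Gamma_1g,\Gamma_2g_0gu):g\in G\}$ for some $g_0$ and $u$. This set is a copy of $\Gamma_0\backslash G$, where $\Gamma_0=\Gamma_1\cap g_0\inv\Gamma_2g_0$. So the map defines a $U$-equivariant section $\Up$ of the covering $\Gamma_0\backslash G\to X_1$. Apply Theorem \ref{thm:asymptotic} to $\Up$, with $\Gamma_0$ in place of $\Gamma_2$. For any finite $S\subset\Gamma_1$, we obtain \eqref{eq:Ys} for the point $Y_s=\Up(\Gamma_1g)g\inv\hg_s$. This point lies in the uniformly discrete set $\Gamma_0\backslash\hG_1$, so it is fixed by $S$ for large $s$. Hence a conjugate of $\langle S\rangle$ lies in $\Gamma_0$.
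\end{proof}

The construction is modeled on the wave operators of scattering theory.

\begin{lemma}\label{lem:wave}
Let $E\subseteq X_1$ be a Borel set, $F:E\to X_2$ a Borel map, and $\eps:\R\to(0,\infty)$ a nonincreasing function. Suppose that:
\begin{enumerate}
\item[(a)] $d(F(xg),F(x)g)\le\eps(r(x))$ if $x,xg\in E$ and $d(g,1_G)\le1$;
\item[(b)] $d(x,x')\ll d(F(x),F(x'))+\eps(r(x))$ if $x,x'\in E$ and $d(F(x),F(x'))\le1$.
\end{enumerate}
Let $X_1'$ be the set of $x$ such that $d(xa_{-j},X_1-E)\to\infty$ and
\[\sum_{j\ge0}e^j\eps\big(r(xa_{-j})-C\big)<\infty\quad\text{for every }C>0.\]
Then $X_1'$ is $P$-invariant, and $\psi(x)=\lim_{j\to\infty}F(xa_{-j})a_j$ defines an injective $P$-equivariant map $X_1'\to X_2$. If $x\in X_1'$ and $xa_{-j}\in E$ for all $j\ge0$, then
\begin{equation}\label{eq:wave}
d(\psi(x),F(x))\le\sum_{j\ge0}e^{j+1}\eps(r(xa_{-j})).
\end{equation}
\end{lemma}

\begin{proof}
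Put $\psi_j(x)=F(xa_{-j})a_j$ and $\eps_j=\eps(r(xa_{-j}))$. By (a) with $g=a_{-1}$, we have $d(\psi_{j+1}(x),\psi_j(x))\le e^{j+1}\eps_j$. This gives convergence and \eqref{eq:wave}.

For $p\in P$, we have $xpa_{-j}=xa_{-j}p_j$, where $p_j=a_jpa_{-j}$ is bounded. So $X_1'$ is $P$-invariant. If $p$ is close to $1_G$, then (a) with $g=p_j$ gives $d(\psi_j(xp),\psi_j(x)p)\le e^j\eps_j\to0$. Since $P$ is connected, $\psi$ is $P$-equivariant.

Applying \eqref{eq:wave} at $xa_{-j}$ gives $d(\psi(x)a_{-j},F(xa_{-j}))=o(e^{-j})$. If $\psi(x)=\psi(x')$, then (b) implies $d(xa_{-j},x'a_{-j})=o(e^{-j})$, and so $x=x'$.
\end{proof}

\subsection{Surfaces}

The following argument is related to the failure of Mostow-type rigidity for Fuchsian groups of convergence type \cite{AZ}.

\begin{proof}[Proof of Theorem \ref{thm:surface}]
Let $m_1$ be the Haar measure. It is $U$-ergodic \cite{BL}. Since $d\ge3$, the geodesic flow is completely dissipative \cite{Rees}, so $r(xa_{-j})\to\infty$ almost everywhere. By Egorov's theorem and the Borel-Cantelli lemma, there is a sequence $R_j\to\infty$ such that for a.e.\ $x$, we have $r(xa_{-j})\ge2R_j$ for all large $j$. Choose a positive nonincreasing function $\eps$ with $\eps(R_j)\le e^{-2j}$. With $E=X_1$, the set $X_1'$ of Lemma \ref{lem:wave} is then conull.

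The surface $\Sigma=\Gamma_1\backslash\HH^2$ has no cusps, and the limit set of $\Gamma_1$ is the whole circle. So $\Sigma$ has a locally finite decomposition into geodesic pairs of pants \cite{AR}. Let each Fenchel-Nielsen coordinate vary in a small interval about its value for $\Sigma$. The resulting hyperbolic structures can be realized by metrics on $\Sigma$ which, on each compact set, depend smoothly on finitely many of the coordinates. By shrinking the intervals, we can bound the pointwise $C^1$-distance from the original metric by any prescribed positive continuous function on $\Sigma$.

The length of each closed geodesic is a nonconstant real analytic function of finitely many coordinates. So if the coordinates are chosen independently and uniformly in their intervals, then almost surely no length belongs to the countable length spectrum of $\Sigma$. Fix such a choice. The new metric is bi-Lipschitz to the old one, so it is complete and defines a surface $\Gamma_2\backslash\HH^2$.

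Identify $X_i$ with the unit tangent bundles, and let $F:X_1\to X_2$ rescale tangent vectors. The vector fields that generate the $G$-action on $X_i$ are determined by the metric and its Levi-Civita connection. Thus $dF$ matches them up to an error controlled by the $C^1$-distance between the metrics. If the prescribed function is small enough, then $F$ is bi-Lipschitz, and it satisfies (a) by Gronwall's inequality. So Lemma \ref{lem:wave} gives an injective $P$-equivariant map $\psi$.

Let $m_2$ be a Haar measure on $X_2$. We have $F_*m_1\le Cm_2$, and both measures are $A$-invariant. By Fatou's lemma, $\psi_*m_1\le Cm_2$. The density of $\psi_*m_1$ is bounded and $P$-invariant. It is therefore a $\Gamma_2$-invariant function on the circle $G/P$, and its Poisson integral is a bounded harmonic function on $\Gamma_2\backslash\HH^2$.

By a theorem of Kanai \cite{Kanai}, a complete manifold of dimension at most $d$, with Ricci curvature bounded below and positive injectivity radius, has no nonconstant positive harmonic functions if it is quasi-isometric to $\R^d$. This applies to $\Gamma_2\backslash\HH^2$. Hence the density is constant, and $\psi_*m_1$ is a Haar measure. Since the length spectra are disjoint, Lemma \ref{lem:test} shows that $\psi$ is not algebraic.
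\end{proof}

\subsection{Degenerate surface groups}

Let $n=3$, so that $\fg=\mathfrak{sl}_2(\C)$. Let $\hat N=\hG_1\backslash\HH^3$ be a closed manifold that fibers over the circle with fiber group $\Gamma_1$. Put $N=\Gamma_1\backslash\HH^3$, and let $\phi\in\hG_1$ generate $\hG_1/\Gamma_1$. The stable translation length of $\phi$ on $N$ is
\[\beta=\lim_{k\to\infty}\frac{\dist_N(o,\phi^ko)}k=\inf_{k\ge1}\frac{\dist_N(o,\phi^ko)}k>0.\]

McMullen constructed singly degenerate manifolds that approach an end of $N$ exponentially fast \cite[Chapter 3]{McMullen}. To use Lemma \ref{lem:wave}, we need the rate to be strictly greater than one.

\begin{proposition}\label{prop:gap}
Every eigenvalue $z$ of $\phi$ on $H^1(\Gamma_1,\fg)$ satisfies $\big|\log|z|\big|>\beta$.
\end{proposition}

Kapovich proved that $|z|\ne1$ \cite{Kapovich}. The weak form of our inequality is the counterpart of the decay estimate for harmonic strain fields due to Brock and Bromberg \cite{BB}, and it rests on the same Bochner formula. Strictness will come from the following lemma.

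\begin{lemma}\label{lem:lipschitz}
There is a $1$-Lipschitz function $f:N\to\R$ with $f\circ\phi=f+\beta$, such that $|df|<1$ on a set of positive measure.
\end{lemma}

\begin{proof}
The set $\mathcal L$ of $1$-Lipschitz functions with $f\circ\phi=f+\beta$ is convex. It contains $p\mapsto\inf_{k\in\Z}(k\beta+\dist_N(p,\phi^ko))$. Suppose that $|df|=1$ almost everywhere for all $f\in\mathcal L$. By strict convexity of the norm, any two elements of $\mathcal L$ then differ by a constant.

Fix $f\in\mathcal L$ and a small $r_0>0$, and let $B$ be the ball of radius $r_0$ about a point $p$. Replace $f$ on $B$ by the largest or the smallest $1$-Lipschitz extension of $f|_{\partial B}$, and do the same on the translates of $B$. The result lies in $\mathcal L$, so it equals $f$. Thus there are $q,q'\in\partial B$ with $f(q)+r_0=f(p)=f(q')-r_0$. It follows that $f$ increases at unit speed along a diameter of $B$.

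A broken geodesic along which $f$ increases at unit speed cannot have a corner. So this diameter is unique and depends continuously on $p$, and the diameters fit together to form a continuous foliation of $\hat N$ by geodesics. Zeghib proved that no closed hyperbolic $3$-manifold has such a foliation \cite{Zeghib}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
By the inflation-restriction sequence, $H^1(\hG_1,\fg\otimes\chi)\ne0$ for a character $\chi$ of $\hG_1/\Gamma_1$ with $\chi(\phi)=z^{\pm1}$. Write $|\chi(\phi)|=e^{\zeta\beta}$. We must show that $|\zeta|>1$.

Let $\mathcal V$ be the flat bundle on $\hat N$ associated with $\fg\otimes(\chi/|\chi|)$, with its canonical Hermitian metric. In this proof, $d$ denotes the exterior derivative. The Matsushima-Murakami formula \cite{MM} writes the Laplacian on $\mathcal V$-valued forms as the sum of a nonnegative operator and the algebraic operator $T^*T+TT^*$. Here $T=\sum e^i\wedge J_i$, and $J_i$ is the adjoint action of the unit translation along the $i$-th vector of an orthonormal frame.

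We can identify a fiber of $\mathcal V$ with $\C^3$ so that $J_iv=\sqrt{-1}\,e_i\times v$. A $1$-form is then a $3\times3$ matrix $\omega$, and
\[(T^*T+TT^*)\omega=2\omega-\omega^{\mathsf T}+(\operatorname{tr}\omega)I.\]
The eigenvalues of this operator are $1$, $3$ and $4$. Hence every $\mathcal V$-valued $1$-form satisfies
\begin{equation}\label{eq:bochner}
\|\omega\|^2\le\|d\omega\|^2+\|d^*\omega\|^2.
\end{equation}

Let $f$ be as in Lemma \ref{lem:lipschitz}. Choose smooth functions $f_j$ with $f_j\circ\phi=f_j+\beta$, such that the $df_j$ are uniformly bounded and converge to $df$ almost everywhere. Multiplication by $e^{\zeta f_j}$ identifies the cohomology of the Witten-deformed differential $d+\zeta\,df_j\wedge$ on $\mathcal V$ with $H^*(\hG_1,\fg\otimes\chi)$. By Hodge theory, there is a $1$-form $\omega_j$ of norm one with
\[d\omega_j=-\zeta\,df_j\wedge\omega_j\quad\text{and}\quad d^*\omega_j=-\zeta\,\iota_{\nabla f_j}\omega_j.\]
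Thus $\|d\omega_j\|^2+\|d^*\omega_j\|^2=\zeta^2\int|df_j|^2|\omega_j|^2$. A subsequence converges weakly in $W^{1,2}$ and strongly in $L^2$ to a form $\omega$ of norm one. By \eqref{eq:bochner},
\[1\le\|d\omega\|^2+\|d^*\omega\|^2\le\zeta^2\int_{\hat N}|df|^2|\omega|^2.\]
If $|\zeta|\le1$, then equality holds throughout. So $\omega$ is an eigenform of the Laplacian. It is therefore real analytic, and nonzero almost everywhere. But then the integral is less than one by the choice of $f$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kleinian}]
By Proposition \ref{prop:gap}, we can fix constants with
\[\beta<\beta'<\min_z\big|\log|z|\big|,\qquad1<\kappa<\beta'/\beta,\qquad1/\kappa<\kappa'<1.\]
Let $m_1\in\cM(\Gamma_1)$ have exponent $\delta>5/(1-\kappa')$.

\smallskip
\textbf{Step 1: typical geodesics escape quickly.} By \eqref{eq:exponent} and \eqref{eq:growth}, for each $R\ge0$,
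\[m_1\{x:r(xa_{-j})<R+\kappa'j\}\ll_Re^{(2-\delta+(\delta+3)\kappa')j}.\]
The right side is summable in $j$. Hence the set
\[\mathcal N_R=\{x:r(xa_{-j})<R+\kappa'j\text{ for some integer }j\ge0\}\]
has finite measure, and a.e.\ $x$ satisfies $r(xa_{-j})\ge\kappa'j$ for all large $j$. In particular, $xa_{-j}$ leaves through one of the two ends of $N$. By $U$-ergodicity, the end is the same for a.e.\ $x$. Replacing $\phi$ by $\phi\inv$ if necessary, we assume that it is the end approached by $\phi^ko$ as $k\to+\infty$.

\smallskip
\textbf{Step 2: the group $\Gamma_2$.} By \cite[Chapter 3]{McMullen}, there is a discrete faithful representation $\varrho:\Gamma_1\to G$, with singly degenerate image $\Gamma_2$, such that the conjugacy classes of $\gamma\mapsto\varrho(\phi^k\gamma\phi^{-k})$ converge to the class of the inclusion as $k\to+\infty$.

Near the inclusion, $G$ acts freely and properly on representations by conjugation. The quotient is a manifold with tangent space $H^1(\Gamma_1,\fg)$ at the inclusion \cite{Goldman}, which is a hyperbolic fixed point of $\phi$. An orbit converging to it lies on the stable manifold, and so converges at the rate $O(e^{-\beta'k})$. Thus there are $c_k\in G$, $k\ge0$, such that
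\[\varrho_k(\gamma):=c_k\inv\varrho(\phi^k\gamma\phi^{-k})c_k\quad\text{satisfies}\quad d(\varrho_k(\gamma),\gamma)\ll_\gamma e^{-\beta'k}.\]
The limit $\Gamma_1$ is tame and its limit set is the whole sphere, so the convergence is also geometric \cite[\S9]{Canary}. Consequently,
\begin{equation}\label{eq:strong}
\{\gamma\in\Gamma_1:\varrho_k(\gamma)\in\mathcal C\text{ for some }k\}\text{ is finite for each compact }\mathcal C\subset G.
\end{equation}

For $\sigma=\gamma\phi^i\in\hG_1$ with $\gamma\in\Gamma_1$, and for $k\ge\max(0,-i)$, put
\[\sigma_k=c_k\inv\varrho(\phi^k\gamma\phi^{-k})c_{k+i}.\]
A direct computation gives
\begin{equation}\label{eq:conj}
\sigma_k\,\varrho_{k+i}(\gamma')\,\sigma_k\inv=\varrho_k(\sigma\gamma'\sigma\inv)\quad\text{for all }\gamma'\in\Gamma_1.
\end{equation}
So $\sigma\inv\sigma_k$ conjugates one representation that is $O_\sigma(e^{-\beta'k})$-close to the inclusion into another. Since the action is free and proper,
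\begin{equation}\label{eq:sigma}
d(\sigma_k,\sigma)\ll_\sigma e^{-\beta'k}.
\end{equation}

\smallskip
\textbf{Step 3: the map $F$.} Let $\mathcal D$ be a bounded Borel fundamental domain for $\hG_1$ in $G$. Define
\[E=\{\Gamma_1\phi^kh:k\ge0,\ h\in\mathcal D\}\quad\text{and}\quad F(\Gamma_1\phi^kh)=\Gamma_2c_kh.\]
For $x=\Gamma_1\phi^kh\in E$ we have $r(x)\le(\beta+o(1))k+O(1)$, so $e^{-\beta'k}\ll e^{-\kappa r(x)}$. We verify the hypotheses of Lemma \ref{lem:wave} with $\eps(r)=Ce^{-\kappa r}$ for a large constant $C$.

For (a), write $hg=\sigma h'$ with $h'\in\mathcal D$. Then $\sigma$ lies in a fixed finite subset of $\hG_1$. We have $F(xg)=\Gamma_2c_k\sigma_kh'$ and $F(x)g=\Gamma_2c_k\sigma h'$, so (a) follows from \eqref{eq:sigma}.

For (b), suppose that $x'=\Gamma_1\phi^{k+i}h'\in E$ and $F(x')=F(x)g$ with $d(g,1_G)\le R$. Then $hg(h')\inv=\sigma_k$ for some $\sigma\in\Gamma_1\phi^i$. In particular, $\sigma_k$ is bounded. Let $\gamma'$ run over a finite generating set of $\Gamma_1$. By \eqref{eq:conj} and \eqref{eq:strong}, the elements $\sigma\gamma'\sigma\inv$ lie in a finite set depending only on $R$. As $\Gamma_1$ has trivial centralizer, the same is true of $\sigma$. Now $x'=xh\inv\sigma h'$, and $d(h\inv\sigma h',g)\ll_Re^{-\beta'k}$ by \eqref{eq:sigma}. Taking $R=1$ gives (b). Taking $R$ arbitrary shows that preimages of bounded sets under $F$ are bounded.

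Since $\kappa\kappa'>1$, Step 1 shows that $X_1'$ is conull. We obtain an injective $P$-equivariant map $\psi:X_1'\to X_2$. The measure $m_2=\psi_*m_1$ is $U$-invariant and ergodic.

\smallskip
\textbf{Step 4: $m_2$ is a Radon measure.} Let $\mathcal C\subset X_2$ be compact, let $R$ be large, and let $x\in X_1'-\mathcal N_R$. Then $r(xa_{-j})\ge R+\kappa'j$ for all $j\ge0$. The points $xa_{-j}$ therefore cannot pass from one end of $N$ to the other, and they all lie in $E$. By \eqref{eq:wave}, $d(\psi(x),F(x))$ is bounded independently of $x$ and $R$. Since $r(x)\ge R$ and preimages of bounded sets under $F$ are bounded, we have $\psi(x)\notin\mathcal C$ if $R$ is large enough. Thus $m_2(\mathcal C)\le m_1(\mathcal N_R)<\infty$.

\smallskip
Finally, $\Gamma_1$ is finitely generated and its limit set is the whole sphere, while $\Gamma_2$ has a nonempty domain of discontinuity. By Lemma \ref{lem:test}, $\psi$ is not algebraic.
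\end{proof}

\begin{thebibliography}{99}

\bibitem{AR} V. \'Alvarez and J. M. Rodr\'iguez, \emph{Structure theorems for Riemann and topological surfaces}, J. London Math. Soc. 69 (2004).

\bibitem{AZ} K. Astala and M. Zinsmeister, \emph{Mostow rigidity and Fuchsian groups}, C. R. Acad. Sci. Paris 311 (1990).

\bibitem{BL} M. Babillot and F. Ledrappier, \emph{Geodesic paths and horocycle flow on abelian covers}, in Lie groups and ergodic theory (Mumbai, 1996), Tata Inst. Fund. Res., 1998.

\bibitem{BB} J. Brock and K. Bromberg, \emph{Geometric inflexibility and 3-manifolds that fiber over the circle}, J. Topol. 4 (2011).

\bibitem{Burger} M. Burger, \emph{Horocycle flow on geometrically finite surfaces}, Duke Math. J. 61 (1990).

\bibitem{Canary} R. D. Canary, \emph{A covering theorem for hyperbolic 3-manifolds and its applications}, Topology 35 (1996).

\bibitem{CG} S. S. Chen and L. Greenberg, \emph{Hyperbolic spaces}, in Contributions to analysis, Academic Press, 1974.

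\bibitem{ChoiKim} I. Choi and D. M. Kim, \emph{Classification of horospherical invariant measures in higher rank: the full story}, arXiv:2601.22668.

\bibitem{FS} L. Flaminio and R. Spatzier, \emph{Geometrically finite groups, Patterson-Sullivan measures and Ratner's rigidity theorem}, Invent. Math. 99 (1990).

\bibitem{Goldman} W. M. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).

\bibitem{Hochman} M. Hochman, \emph{A ratio ergodic theorem for multiparameter non-singular actions}, J. Eur. Math. Soc. 12 (2010).

\bibitem{Kanai} M. Kanai, \emph{Rough isometries, and combinatorial approximations of geometries of non-compact Riemannian manifolds}, J. Math. Soc. Japan 37 (1985).

\bibitem{Kapovich} M. Kapovich, \emph{On the dynamics of pseudo-Anosov homeomorphisms on representation varieties of surface groups}, Ann. Acad. Sci. Fenn. Math. 23 (1998).

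\bibitem{LL} O. Landesberg and E. Lindenstrauss, \emph{On Radon measures invariant under horospherical flows on geometrically infinite quotients}, Int. Math. Res. Not. (2022); arXiv:1910.08956.

\bibitem{LS} F. Ledrappier and O. Sarig, \emph{Invariant measures for the horocycle flow on periodic hyperbolic surfaces}, Israel J. Math. 160 (2007).

\bibitem{MM} Y. Matsushima and S. Murakami, \emph{On vector bundle valued harmonic forms and automorphic forms on symmetric Riemannian manifolds}, Ann. of Math. 78 (1963).

\bibitem{McMullen} C. T. McMullen, \emph{Renormalization and 3-manifolds which fiber over the circle}, Ann. of Math. Stud. 142, Princeton University Press, 1996.

\bibitem{MO} A. Mohammadi and H. Oh, \emph{Classification of joinings for Kleinian groups}, Duke Math. J. 165 (2016).

\bibitem{MO2} A. Mohammadi and H. Oh, \emph{Invariant Radon measures for unipotent flows and products of Kleinian groups}, Proc. Amer. Math. Soc. 146 (2018).

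\bibitem{OhPan} H. Oh and W. Pan, \emph{Local mixing and invariant measures for horospherical subgroups on abelian covers}, Int. Math. Res. Not. (2019).

\bibitem{Pan} W. Pan, \emph{Joining measures for horocycle flows on abelian covers}, J. Mod. Dyn. 12 (2018).

\bibitem{Ratner82} M. Ratner, \emph{Rigidity of horocycle flows}, Ann. of Math. 115 (1982).

\bibitem{Ratner83} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983).

\bibitem{Ratner91} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991).

\bibitem{Rees} M. Rees, \emph{Checking ergodicity of some geodesic flows with infinite Gibbs measure}, Ergodic Theory Dynam. Systems 1 (1981).

\bibitem{Roblin03} T. Roblin, \emph{Ergodicit\'e et \'equidistribution en courbure n\'egative}, M\'em. Soc. Math. Fr. 95 (2003).

\bibitem{Roblin05} T. Roblin, \emph{Un th\'eor\`eme de Fatou pour les densit\'es conformes avec applications aux rev\^etements galoisiens en courbure n\'egative}, Israel J. Math. 147 (2005).

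\bibitem{Sarig} O. Sarig, \emph{Invariant Radon measures for horocycle flows on abelian covers}, Invent. Math. 157 (2004).

\bibitem{Warren} J. M. Warren, \emph{On factor rigidity and joining classification for infinite volume rank one homogeneous spaces}, arXiv preprint, 2019.

\bibitem{Winter} D. Winter, \emph{Mixing of frame flow for rank one locally symmetric spaces and measure classification}, Israel J. Math. 210 (2015).

\bibitem{Zeghib} A. Zeghib, \emph{Sur les feuilletages g\'eod\'esiques continus des vari\'et\'es hyperboliques}, Invent. Math. 114 (1993).

\bibitem{Zimmer} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
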